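\documentclass[reqno,11pt]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OK}{\mathcal{O}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cc}{{\bm{c}}}
\newcommand{\hh}{{\bm{h}}}
\newcommand{\ve}{\varepsilon}
\newcommand{\RcG}{\mathcal{R}_{\bm{c}}^{\mathrm{G}}}
\newcommand{\RcB}{\mathcal{R}_{\bm{c}}^{\mathrm{B}}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\hat}{\widehat}
\renewcommand{\le}{\leqslant}
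\renewcommand{\ge}{\geqslant}

\title[Sums of three cubes without the Ratios Conjecture]{Sums of three cubes over a function field without the Ratios Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $q$ coprime to $3$, we give an unconditional lower bound for the number of elements of $\FF_q[t]$ of norm at most $X$ that are sums of three cubes of minimal degree. The bound is $\gg X/\log\log X$ for even $q$ and $\gg X/(\log X)^{1/4+\ve}$ for odd $q$. It improves on the bound $X^{1-\ve}$, and misses positive density only by the logarithmic factors shown.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Sums of three non-negative cubes are expected to have positive density among the natural numbers. Wang \cite{Wang} has deduced this from several unproved hypotheses, among them the Riemann hypothesis and the Ratios Conjecture for a family of Hasse--Weil $L$-functions.

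We study the same question for the ring $\OK=\FF_q[t]$ inside $K=\FF_q(t)$. Let $p$ be the characteristic. If $p=3$ then every sum of cubes is a cube, so we exclude this case. Browning, Glas and Wang \cite[Theorem 1.1]{BGW} proved that the sets
\begin{enumerate}
\item $\{x^3+y^3+z^3: x,y,z\in\OK \text{ monic}\}$,
\item $\{k: k=x^3+y^3+z^3 \text{ for some } x,y,z\in \OK \text{ of degree at most } \lceil \frac13\deg k\rceil\}$
\end{enumerate}
have positive lower density, provided that $p>3$ and that a form of the Ratios Conjecture holds. They left the case $p=2$ open. Their sequel \cite{BGW2} obtains a density $1$ statement from a further case of the conjecture.

The best unconditional result that we know of which is valid for every $q$ comes from work of Glas and Hochfilzer \cite{GH}. It gives $\gg q^{(1-\ve)n}$ elements of degree at most $n$ in each set. The geometric treatments of Waring's problem by Sawin \cite{Sawin} and Hase-Liu \cite{HL} need $q$ to be large, and they need more than the six cubes that are relevant here.

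Our main result assumes no conjecture, allows $p=2$, and places no condition on the size of $q$. Fix $\ve>0$ and put
\[
\LL(n)=\begin{cases}\log n&\text{if } p=2,\\ n^{1/4+\ve}&\text{if } p>3.\end{cases}
\]

\begin{theorem}\label{thm:main}
Suppose that $p\ne3$ and $n\ge 6$. Then each of the sets \textup{(1)} and \textup{(2)} contains $\gg q^n/\LL(n)$ polynomials of degree at most $n$.
\end{theorem}

The statement one would really like has $\LL(n)=1$, which is positive density for every $q$ coprime to $3$. We have not been able to prove it, and \S~\ref{sec:final} says where the arguments stop.

As in \cite{BGW}, the problem is reduced by Cauchy--Schwarz to bounding
\[
N(P)=\#\{\bm x\in\OK^6: x_1^3+\dots+x_6^3=0,\ |x_1|=\dots=|x_6|=|P|\},
\]
where $|P|=q^{\deg P}$. The diagonal solutions give $N(P)\gg|P|^3$, and \cite[Theorem 1.1]{GH} gives $N(P)\ll|P|^{3+\ve}$.

\begin{theorem}\label{thm:count}
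Let $\deg P\ge2$. Then
\[
N(P)\ll\begin{cases}|P|^3\log\log|P|&\text{if } p=2,\\ |P|^3(\log|P|)^{1/4+\ve}&\text{if } p>3.\end{cases}
\]
\end{theorem}

When $p=2$ we also obtain the weak-type form of the conjectured bound, with no loss at all. Let $f_d(\alpha)=\sum_{\deg x\le d}\psi(\alpha x^3)$ be the cubic Weyl sum, in the notation of \S~\ref{sec:back}.

\begin{theorem}\label{thm:weak}
Suppose that $p=2$. Uniformly for $d\ge0$ and $\lambda>0$, we have
\[
\meas\{\alpha\in\TT:|f_d(\alpha)|\ge\lambda q^{d/2}\}\ll\lambda^{-6}.
\]
\end{theorem}

The exponent $6$ is best possible, as one sees from $\alpha$ near $0$. By integration, the theorem gives $\int_\TT|f_d|^s\ll_s q^{sd/2}+q^{(s-3)d}$ for every positive $s\neq 6$.

The two cases of Theorem \ref{thm:count} have unrelated proofs, whose main features are as follows.
\begin{enumerate}
\item For $p>3$ we keep the unconditional parts of the circle method of \cite{BGW}, and replace the Ratios Conjecture by Proposition \ref{prop:good}. We prove that proposition by the method that Soundararajan \cite{S1,S2} developed for moments of $\zeta(s)$ and sums of the M\"obius function, with truncated exponentials as in \cite{Harper,RS}. Related estimates for negative moments over function fields are in \cite{BFK}. We never need a negative moment at a fixed shift, since our contour is allowed to depend on the $L$-function.
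\item For $p=2$ the Weyl sum is a quadratic Gauss sum over $\FF_2$, so that its size is controlled by a radical. (Such sums were studied by Car \cite{Car}.) We bound the radical by passing to its multiples of a prime, in the spirit of Vaughan's work on cubes \cite{Vaughan}. This short argument uses no $L$-functions. It proves Theorem \ref{thm:weak}, and hence that $N(P)\ll|P|^3\log|P|$.
\item To reach $\log\log|P|$, we show that the prime in this descent must divide an explicit invariant $\Phi$, which rarely vanishes. A well chosen prime then gives a further saving.
\end{enumerate}

\section{Background}\label{sec:back}

Let $K_\infty=\FF_q((t^{-1}))$ and $\TT=\{\alpha\in K_\infty:|\alpha|<1\}$, with Haar measure normalised by $\meas\TT=1$. Put $\psi(\sum a_it^i)=\exp(2\pi i\Tr_{\FF_q/\FF_p}(a_{-1})/p)$. We identify $\TT$ with $K_\infty/\OK$, which is dual to $\OK$. Thus every finite subgroup $H\subset\OK$ satisfies
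\begin{equation}\label{eq:orth}
\meas\{\alpha\in\TT:\psi(\alpha x)=1\text{ for all }x\in H\}=1/\#H.
\end{equation}
We write $\hat M=q^M$ and $\BB_d=\{x\in\OK:\deg x\le d\}$. The letters $\varpi$ and $\pi$ denote monic primes when they refer to polynomials, and $\omega(h)$ is the number of primes dividing $h$. Implied constants may depend on $q$ and $\ve$.

\subsection*{Exponential sums}
For the rest of this section let $p>3$. Put $F=x_1^3+\dots+x_6^3$. Its dual form $F^*$ has degree $48$, and the coefficient of $c_1^{48}$ lies in $\FF_q^\times$. Let $\mathcal S_1=\{\cc\in\OK^6:F^*(\cc)\ne0\}$. For monic $r$, put
\[
S_r(\cc)=\sum_{\substack{|a|<|r|\\ \gcd(a,r)=1}}\sum_{|\bm x|<|r|}\psi\Big(\frac{aF(\bm x)-\cc\cdot\bm x}{r}\Big),\qquad S^\natural_r(\cc)=|r|^{-7/2}S_r(\cc).
\]
Let $\RcG$ be the set of monic $r$ coprime to $F^*(\cc)$, and let $\RcB$ be the set of monic $r$ all of whose prime factors divide $F^*(\cc)$. Define
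\[
A_R(\cc)=\hat R^{-1/2}\sum_{\substack{r\in\RcG\\|r|=\hat R}}S^\natural_r(\cc),\qquad
B_R(\cc)=\hat R^{-1/2}\sum_{\substack{r\in\RcB\\|r|=\hat R}}|S^\natural_r(\cc)|.
\]
Finally let $s_\varpi(\cc)=S^\natural_\varpi(\cc)\mathbf 1_{\varpi\nmid F^*(\cc)}$, which is real and depends only on $\cc\bmod\varpi$. For $\cc\in\mathcal S_1$, let $\Lambda(s,\cc)$ be the completed, analytically normalised $L$-function of the middle cohomology of $F(\bm x)=\cc\cdot\bm x=0$, and let $\lambda_\cc(\varpi)$ be its coefficient at $\varpi$.

The next two propositions collect what we use from \cite{BGW}. All of it is proved there unconditionally.

\begin{proposition}\label{prop:local}
Let $\cc\in\mathcal S_1$.
\begin{enumerate}
\item $S_r(\cc)$ is multiplicative in $r$. If $\varpi\nmid F^*(\cc)$, then $S_{\varpi^l}(\cc)=0$ for $l\ge2$, and $s_\varpi(\cc)=-\lambda_\cc(\varpi)+O(|\varpi|^{-1/2})\ll1$.
\item On $(\OK/\varpi)^6$, the mean of $s_\varpi$ is $O(|\varpi|^{-1})$ and the mean of $s_\varpi^2$ is $1+O(|\varpi|^{-1})$.
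\item Each local factor of $\Lambda(s,\cc)$ has at most $10$ inverse roots, all of modulus at most $1$. We have $\Lambda(s,\cc)=P_1(q^{-s})/(P_0(q^{-s})P_2(q^{-s}))$, where $P_i(0)=1$ and the roots of the polynomial $P_i$ have modulus $q^{-i/2}$. Moreover $\deg P_0,\deg P_2\ll1$ and $\deg P_1\ll1+\log|\cc|$.
\item $A_R(\cc)\ll(|\cc|\hat R)^\ve$.
\end{enumerate}
\end{proposition}

Part (1) is in \S~2 of \cite{BGW} and the proof of Proposition 4.3 there. Part (2) follows from the point count averages displayed in the proof of Proposition 3.5. Parts (3) and (4) are Propositions 3.1 and 6.9.

\subsection*{Delta method}
We split $N(P)$ into $O(1)$ pieces according to the leading coefficients of the $x_i$.

\begin{proposition}\label{prop:delta}
Each piece of $N(P)$ is equal to $E(P)+O(|P|^3)$, where
\[
E(P)=|P|^6\sum_{\substack{\cc\in\mathcal S_1\\ c_1\cdots c_6\ne0}}\ \sum_{\substack{r\text{ monic}\\|r|\le\hat Q}}|r|^{-6}S_r(\cc)I_r(\cc),
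\]
for some $\hat Q\asymp|P|^{3/2}$ and certain integrals $I_r(\cc)$. The following also hold.
\begin{enumerate}
\item $I_r(\cc)$ depends on $r$ only through $|r|$, and $I_r(\cc)\ll|P|^{-3}(1+|P\cc/r|)^{-2}$.
\item $I_r(\cc)=0$ unless $|\cc|\ll|P|^{1/2}$ and $|F^*(P\cc/r)|\ll1+|P\cc/r|^{47}$.
\item There are constants $\delta,\eta\in(0,1)$ such that, for $0\le R\le3Z$,
\[
\sum_{\substack{\cc\in\mathcal S_1,\ |\cc|\le\hat Z\\c_1\cdots c_6\ne0}}B_R(\cc)^{2+\delta}\ll\hat Z^6\hat R^{-\eta}.
\]
\end{enumerate}
\end{proposition}

The vectors $\cc$ omitted from $E(P)$ are treated in Propositions 9.1 and 10.1 of \cite{BGW}, and at the beginning of \S~8 there. Parts (1) and (2) are Lemmas 5.1, 5.5, 5.6 and 5.8, in the form in which they are applied in \S~8. Part (3) is Theorem 7.1.

\section{Moments of good exponential sums}

In this section $p>3$, and we prove our substitute for the Ratios Conjecture.

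\begin{proposition}\label{prop:good}
Let $Z\ge1$ and $0\le R\le12Z$ be integers. Then
\[
\sum_{\cc\in\mathcal S_1,\ |\cc|\le\hat Z}|A_R(\cc)|^2\ll\hat Z^6Z^{1/2+\ve}.
\]
\end{proposition}

We may assume that $Z$ is large. Let $\PP$ and $\EE$ refer to a uniformly random $\cc\in\BB_Z^6$. By the Chinese remainder theorem, the residues of $\cc$ modulo any set of primes of total degree at most $Z$ are independent and uniform. We call this \emph{limited independence}. A tilde over a sum of functions of the residues $\cc\bmod\varpi$ means that all the residues are replaced by independent uniform ones.

\subsection{The explicit formula}
Let $\cc\in\mathcal S_1\cap\BB_Z^6$. By Proposition \ref{prop:local}(1),
\begin{equation}\label{eq:gen}
\sum_{R\ge0}A_R(\cc)u^R=\prod_\varpi\big(1+s_\varpi|\varpi|^{-1/2}u^{\deg\varpi}\big)=G_0(u)\exp\Big(\sum_{k\ge1}\frac{g_ku^k}{k}\Big).
\end{equation}
Here $G_0$ is the product over primes of degree below a constant, chosen so that $|s_\varpi|\,|\varpi|^{-1/2}\le\frac12$ for all other primes. Thus $G_0(u)\ll1$ for $|u|\le1$. Expanding the logarithm gives
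\begin{equation}\label{eq:gk}
g_k=\frac{k}{q^{k/2}}\sum_{\deg\varpi=k}s_\varpi-\frac{k}{2q^{k/2}}\sum_{\deg\varpi=k/2}s_\varpi^2+\delta_k,\qquad\sum_k|\delta_k|\ll1.
\end{equation}
Put $u=q^{1/2-s}$, and write $P_1(q^{-s})=\prod_j(1-\omega_ju)$ and $P_2(q^{-s})=\prod_i(1-q^{1/2}\gamma_iu)$, with $|\omega_j|=|\gamma_i|=1$. Compare the coefficients of $u^k/k$ in the two expressions for $\log\Lambda(s,\cc)$. Higher prime powers, the infinite place and $P_0$ contribute $O(1)$. The primes of degree $k$ that divide $F^*(\cc)$ have total degree at most $48Z$. Hence
\begin{equation}\label{eq:explicit}
g_k=\sum_j\omega_j^k-q^{k/2}\sum_i\gamma_i^k+e_k,\qquad e_k\ll1+Zq^{-k/2}.
\end{equation}
We say that $\cc$ is \emph{regular} if $\cc\in\mathcal S_1$ and $P_2=1$.

\begin{lemma}\label{lem:irregular}
The vectors that are not regular contribute $O(\hat Z^6)$ to the sum in Proposition \ref{prop:good}.
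\end{lemma}

\begin{proof}
Let $b$ be a uniform bound for $\deg P_2$, and put $k_1=\lfloor Z/(2\cdot7^b)\rfloor$. Suppose that $P_2\ne1$. By Dirichlet's approximation theorem, there is a $k=jk_1$ with $1\le j\le7^b$ such that $\operatorname{Re}\gamma_i^k\ge\frac12$ for all $i$. Then \eqref{eq:gk} and \eqref{eq:explicit} show that $\Sigma_k=q^{-k/2}\sum_{\deg\varpi=k}s_\varpi$ satisfies $|\Sigma_k|\gg q^{k/2}/k$. On the other hand $2k\le Z$, so limited independence and Proposition \ref{prop:local}(2) give $\EE\,\Sigma_k^2\ll1$. The proportion of such $\cc$ is therefore $O(Z^2q^{-k_1})$. This is a power saving in $\hat Z$, and the lemma follows from Proposition \ref{prop:local}(4).
\end{proof}

\subsection{A pointwise bound}

\begin{lemma}\label{lem:majorant}
For each integer $X\ge1$ there are real numbers $a_k=1/k+O(1/X)$, for $1\le k<X$, such that
\[
-\log|1-e^{-1/X+i\theta}|\le\frac1X+\sum_{k<X}a_k\cos k\theta\qquad(\theta\in\mathbb R).
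\]
\end{lemma}

\begin{proof}
The left side is $\int_0^{e^{-1/X}}(\mathcal P_x(\theta)-1)\dd x/(2x)$, where $\mathcal P_x(\theta)=(1-x^2)|1-xe^{i\theta}|^{-2}$ is the Poisson kernel. Since $|1-x^Xe^{iX\theta}|\ge1-x^X$, we have
\[
\mathcal P_x(\theta)\le\frac{1-x^2}{(1-x^X)^2}\Big|\sum_{0\le j<X}x^je^{ij\theta}\Big|^2=\frac{1+x^X}{1-x^X}+2\sum_{1\le k<X}\frac{x^k-x^{2X-k}}{(1-x^X)^2}\cos k\theta.
\]
After integration the constant term becomes $-X^{-1}\log(1-e^{-1})\le1/X$. The coefficient of $\cos k\theta$ becomes the integral of $x^{k-1}+O(x^{X-1})$, which is $1/k+O(1/X)$.
\end{proof}

Given $X$ and a prime $\varpi$ of degree $k<X$, put
\[
\xi_\varpi(\theta)=ka_k\frac{s_\varpi}{|\varpi|^{1/2}}\cos k\theta-\frac{s_\varpi^2}{2|\varpi|}\cos2k\theta.
\]
For real $1\le X_1\le X_2\le X$, let $Y(\theta;X_1,X_2)$ be the sum of $\xi_\varpi(\theta)$ over $X_1\le\deg\varpi<X_2$.

\begin{lemma}\label{lem:pointwise}
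There is a constant $C_1\ge1$ such that, for every regular $\cc$ and every integer $1\le X\le Z$,
\[
|A_R(\cc)|\le e^{C_1Z/X}\int_0^{2\pi}e^{Y(\theta;1,X)}\frac{\mathrm d\theta}{2\pi}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:explicit}, the series on the right of \eqref{eq:gen} converges for $|u|<1$. Let $u=e^{-1/X+i\theta}$, and apply Lemma \ref{lem:majorant} to each of the $O(Z)$ numbers $\omega_j$. This gives
\[
\operatorname{Re}\sum_k\frac{g_ku^k}k\le\sum_{k<X}a_kg_k\cos k\theta+O\Big(\frac ZX+\frac1X\sum_{k<X}|e_k|+\sum_{k\ge X}\frac{|e_k|e^{-k/X}}k\Big).
\]
The error term is $O(Z/X)$. By \eqref{eq:gk}, the main term is $Y(\theta;1,X)+O(1)$. Here we have used $ka_{2k}=\frac12+O(k/X)$, and the fact that the square terms with $X/2\le\deg\varpi<X$ contribute $O(1)$. The lemma now follows from Cauchy's formula, since $|u|^{-R}\le e^{12Z/X}$.
\end{proof}

\subsection{Large deviations}

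\begin{lemma}\label{lem:tail}
Let $\ell\ge2$ be even, with $\ell X_2\le Z$, and put $\sigma=1+\log(X_2/X_1)$. There is a constant $C_2$ such that, for all $H>0$,
\[
\PP\Big(\sup_\theta|Y(\theta;X_1,X_2)|\ge H\Big)\le3Z\Big(\frac{C_2(\sigma+\sqrt{\ell\sigma})}H\Big)^{\ell}.
\]
\end{lemma}

\begin{proof}
Write $Y(\theta)=Y(\theta;X_1,X_2)$. The trigonometric polynomial $Y^{\ell/2}$ has degree at most $Z$, so Cauchy--Schwarz and Parseval give $\sup Y^\ell\le3Z\int_0^{2\pi}Y^\ell\dd\theta/2\pi$. By limited independence, $\EE Y(\theta)^\ell=\EE\tilde Y(\theta)^\ell$. Now $\xi_\varpi\ll|\varpi|^{-1/2}$, its mean is $O(|\varpi|^{-1})$, and $\sum|\varpi|^{-1}\le\sigma$ over the primes in question. Hoeffding's inequality therefore gives $(\EE\tilde Y(\theta)^\ell)^{1/\ell}\ll\sigma+\sqrt{\ell\sigma}$. We conclude by Markov's inequality.
\end{proof}

\begin{lemma}\label{lem:fourth}
We have $\EE\big[\mathbf 1_{\cc\text{ regular}}|A_R(\cc)|^4\big]\ll Z^{O(1)}$.
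\end{lemma}

\begin{proof}
Let $C_3$ be a large constant and let $H\ge C_3\log Z$. It suffices to show that the regular $\cc$ with $|A_R(\cc)|>e^H$ have probability at most $6Ze^{-8H}$. By Lemma \ref{lem:pointwise} with $X=1$, there are no such $\cc$ unless $H\le C_1Z$. In that case take
\[
X=\lceil2C_1Z/H\rceil\le3C_1Z/H\le Z,\qquad\ell_1=2\lceil4H\rceil,\qquad X_1=\max(1,Z/\ell_1)\le X.
\]
Lemma \ref{lem:pointwise} gives $\sup_\theta Y(\theta;1,X)\ge H/2$. So one of $Y(\theta;1,X_1)$ and $Y(\theta;X_1,X)$ has supremum at least $H/4$.

The first sum is empty if $X_1=1$. Otherwise apply Lemma \ref{lem:tail} with $\ell=\ell_1\in[8H,10H]$, noting that $\sigma\le2H/C_3$. The probability is at most $3Ze^{-8H}$ if $C_3$ is large enough.

For the second sum we have $X/X_1\le30C_1$, so that $\sigma\ll1$. Apply Lemma \ref{lem:tail} with the largest even $\ell\le H/(3C_1)$. The probability is at most $3Z\cdot O(H^{-1/2})^{\ell}$, which is at most $3Ze^{-8H}$ for large $Z$.
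\end{proof}

\subsection{Proof of Proposition \ref{prop:good}}
Fix a small $\nu>0$, and take
\[
\ell=2\lceil\nu\log Z\rceil,\qquad X=\lfloor Z/\ell\rfloor,\qquad X_1=Z/(\log Z)^3.
\]
Let $\Omega$ be the set of regular $\cc$ such that
\[
\sup_\theta|Y(\theta;1,X_1)|\le(\log Z)^2,\qquad\sup_\theta|Y(\theta;X_1,X)|\le\nu\log Z.
\]
In Lemma \ref{lem:tail} we have $\sigma\ll\log Z$ for the first sum and $\sigma\ll\log\log Z$ for the second. So for large $Z$, each condition fails with probability at most $3Z(\log Z)^{-\ell/3}$, which decays faster than any power of $Z$. By Cauchy--Schwarz and Lemmas \ref{lem:irregular} and \ref{lem:fourth}, the vectors outside $\Omega$ contribute $O(\hat Z^6)$.

For $\cc\in\Omega$, Lemma \ref{lem:pointwise} gives
\begin{equation}\label{eq:onOmega}
|A_R(\cc)|^2\ll Z^{O(\nu)}\int_0^{2\pi}\!\!\int_0^{2\pi}e^{W}\dd\theta_1\dd\theta_2,\qquad W=Y(\theta_1;1,X_1)+Y(\theta_2;1,X_1).
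\end{equation}
Let $J$ be the largest even integer not exceeding $(\log Z)^3$, and put $E_J(x)=\sum_{j\le J}x^j/j!$. For real $x$ we have $E_J(x)>0$ and $|e^x-E_J(x)|\le2^{-J}e^{2|x|}$. On $\Omega$ it follows that $e^W\le E_J(W)+1$. Since $JX_1\le Z$, limited independence yields
\[
\EE[\mathbf 1_\Omega e^W]\le1+\EE E_J(\tilde W)\le1+\EE e^{\tilde W}+2^{-J}\EE e^{2|\tilde W|}.
\]
The last term is $O(1)$, because $\EE e^{\pm2\tilde W}=\prod_{\deg\varpi<X_1}(1+O(|\varpi|^{-1}))\le Z^{O(1)}$.

We evaluate $\EE e^{\tilde W}$ one prime at a time. By Proposition \ref{prop:local}(2), a prime of degree $k$ contributes the factor
\[
1+\frac{(\cos k\theta_1+\cos k\theta_2)^2-\cos2k\theta_1-\cos2k\theta_2}{2|\varpi|}+O\Big(\frac{k}{X|\varpi|}+|\varpi|^{-3/2}\Big).
\]
By the prime polynomial theorem, $\log\EE e^{\tilde W}$ is therefore at most
\[
\sum_{k<X_1}\frac1k\Big(\frac{1+\cos k(\theta_1-\theta_2)+\cos k(\theta_1+\theta_2)}2-\frac{\cos2k\theta_1+\cos2k\theta_2}4\Big)+O(1).
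\]
The partial sums of $\sum k^{-1}\cos k\phi$ lie between $-O(1)$ and $-\log|\sin(\phi/2)|+O(1)$. Hence
\[
\EE e^{\tilde W}\ll Z^{1/2}\Big|\sin\frac{\theta_1-\theta_2}2\,\sin\frac{\theta_1+\theta_2}2\Big|^{-1/2}.
\]
The right side is integrable over $[0,2\pi]^2$. So \eqref{eq:onOmega} gives $\EE[\mathbf 1_\Omega|A_R|^2]\ll_\nu Z^{1/2+O(\nu)}$, and the proposition follows on taking $\nu$ small. \qed

\section{Endgame in odd characteristic}

We now prove Theorem \ref{thm:count} for $p>3$, by estimating the sum $E(P)$ in Proposition \ref{prop:delta}. Choose a positive integer $Z=\frac12\deg P+O(1)$ such that $Q\le3Z$, and such that $|\cc|\le\hat Z$ whenever $I_r(\cc)\ne0$.

Let $|r|=\hat Y$, and put $\xi_Y=\hat Y/\hat Z^3\in[\hat Z^{-3},1]$. Then $|r/P|\asymp\xi_Y\hat Z$. By Proposition \ref{prop:delta}(2), only those $\cc$ contribute that lie in
\[
\mathcal T_Y=\{\cc\in\mathcal S_1:|\cc|\le\hat Z,\ c_1\cdots c_6\ne0,\ |F^*(\cc)|\ll\xi_Y\hat Z^{48}\}.
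\]
Once $c_2,\dots,c_6$ are fixed, $c_1$ must lie within $O(\xi_Y^{1/48}\hat Z)$ of one of $48$ roots. Thus $\#\mathcal T_Y\ll\xi_Y^{1/48}\hat Z^6$.

Write $r=r_1r_2$ with $r_1\in\RcG$ and $r_2\in\RcB$. Proposition \ref{prop:delta}(1) gives
\[
E(P)\ll|P|\sum_{Y\le3Z}\ \sum_{Y_1+Y_2=Y}\ \sum_{\cc\in\mathcal T_Y}|\cc|^{-2}|A_{Y_1}(\cc)|B_{Y_2}(\cc).
\]
Since $Y_1\le3Z$, we may use Proposition \ref{prop:good} on the box $|\cc|\le\hat C$ for every integer $C\ge Z/4$. Hence
\[
\sum_{\cc\in\mathcal S_1,\,|\cc|\le\hat Z}|\cc|^{-4}|A_{Y_1}(\cc)|^2\ll\Big(\hat Z^{3/2}+\sum_{Z/4\le C\le Z}\hat C^2\Big)Z^{1/2+\ve}\ll\hat Z^2Z^{1/2+\ve}.
\]
Put $\kappa=\frac12-\frac1{2+\delta}$. H\"older's inequality with exponents $2$, $2+\delta$ and $1/\kappa$, together with Proposition \ref{prop:delta}(3), now gives
\[
E(P)\ll|P|\,\hat Z^4Z^{1/4+\ve}\sum_{Y\le3Z}\xi_Y^{\kappa/48}\sum_{Y_2\ge0}\hat Y_2^{-\eta/3}\ll|P|^3(\log|P|)^{1/4+\ve}.
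\]
This is the required bound. \qed

\section{Radicals in characteristic two}\label{sec:rad}

In this section and the next, $p=2$. The expression
\[
\pair hx=(h+x)^3-h^3-x^3=h^2x+hx^2
\]
is symmetric, and it is additive in each variable. If $h$ is a non-zero element of a field, then $x\mapsto\pair hx$ has kernel $\{0,h\}$. Define the group
\[
\Rad_d(\alpha)=\{h\in\BB_d:\psi(\alpha\pair hx)=1\text{ for all }x\in\BB_d\},
\]
and let $\rho_d(\alpha)$ be its order. Differencing once gives
\begin{equation}\label{eq:weyl}
|f_d(\alpha)|^2=\sum_{h\in\BB_d}\psi(\alpha h^3)\sum_{x\in\BB_d}\psi(\alpha\pair hx)\le q^{d+1}\rho_d(\alpha).
\end{equation}
Theorem \ref{thm:weak} is therefore a consequence of the following result.

\begin{proposition}\label{prop:weak}
For $d\ge0$ and $\lambda>0$ we have $\meas\{\alpha\in\TT:\rho_d(\alpha)\ge\lambda\}\ll\lambda^{-3}$.
\end{proposition}

By \eqref{eq:orth}, each non-zero $h\in\BB_d$ satisfies
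\begin{equation}\label{eq:first}
\meas\{\alpha\in\TT:h\in\Rad_d(\alpha)\}=2q^{-d-1}.
\end{equation}
Fix a prime $\varpi$ of degree $m\le d$, and put
\[
U_i(\alpha)=\{h\in\OK:\varpi^ih\in\Rad_d(\alpha)\}.
\]
This group is trivial if $im>d$. Otherwise it is contained in $\Rad_{d-im}(\varpi^{3i}\alpha)$, because $\pair{\varpi^ih}{\varpi^ix}=\varpi^{3i}\pair hx$.

\begin{lemma}\label{lem:shift}
For all $a\in\OK$ we have $U_1(\alpha+a/\varpi)=U_1(\alpha)$. Moreover
\[
\frac1{|\varpi|}\sum_{a\bmod\varpi}\rho_d(\alpha+a/\varpi)\le3\,\#U_1(\alpha).
\]
\end{lemma}

\begin{proof}
The group $W=\BB_d\cap\varpi\OK$ has index $|\varpi|$ in $\BB_d$. The pairing $\psi(\alpha\pair hx)$ on $\BB_d\times W$ is unchanged when $a/\varpi$ is added to $\alpha$. Its right kernel is $\varpi U_1(\alpha)$, which proves the first claim. Its left kernel $H$ therefore has order $|\varpi|\,\#U_1(\alpha)$, and $H$ contains every $\Rad_d(\alpha+a/\varpi)$.

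Suppose that $h\in H\setminus W$ lies in this radical for both $a_1$ and $a_2$. Then $\psi((a_1-a_2)\pair hx/\varpi)=1$ for all $x \bmod\varpi$. The values $\pair hx$ form a subgroup of index $2$ in $\OK/\varpi$, so at most two residues $a$ are possible for each such $h$. The sum over $a$ is thus at most $|\varpi|\,\#U_1(\alpha)+2\,\#H$.
\end{proof}

Put $D(h_1,h_2)=h_1h_2(h_1^3+h_2^3)$. Let $n_i(\alpha)$ be the number of pairs $(h_1,h_2)\in U_i(\alpha)^2$ with $\varpi\nmid D(h_1,h_2)$.

\begin{lemma}\label{lem:pairs}
Let $i\in\{1,2\}$ with $im\le d$, and let $E\subset\TT$ be measurable. Then
\[
\int_{\{\alpha:\ \varpi^{3i}\alpha\in E\}}n_i(\alpha)\dd\alpha\le2|\varpi|^{-i-1}\int_E\rho_{d-im}(\beta)^2\dd\beta.
\]
\end{lemma}

\begin{proof}
Write $\alpha=(\beta+a)/\varpi^{3i}$, with $\beta\in\TT$ and $a\in\OK$, $|a|<|\varpi|^{3i}$. Fix $\beta$, and fix $h_1,h_2\in\Rad_{d-im}(\beta)$ with $\varpi\nmid D(h_1,h_2)$. We must show that $h_1,h_2\in U_i(\alpha)$ for a proportion at most $2|\varpi|^{-i-1}$ of the $a$. The condition is that $\psi((\beta+a)\phi_i(\bm x)/\varpi^{2i})=1$ for all $\bm x\in\BB_d^2$, where
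\[
\phi_i(\bm x)=h_1x_1^2+h_2x_2^2+\varpi^i(h_1^2x_1+h_2^2x_2).
\]
Now $\phi_i$ induces a homomorphism $(\OK/\varpi^i)^2\to\OK/\varpi^{2i}$. The admissible $a$, if there are any, form a coset of the annihilator of its image. So it suffices to prove that $\#\ker\phi_i\le2|\varpi|^{i-1}$.

Since $\OK/\varpi$ is perfect, we can write $h_1+h_2\mu^2=\varpi c$ with $\mu,c\in\OK$. The kernel of $\phi_1$ is given by
\[
x_2\equiv\mu x_1,\qquad cx_1^2+(h_1^2+\mu h_2^2)x_1\equiv0\pmod\varpi.
\]
It has at most two elements, because $(h_1^2+\mu h_2^2)^2\equiv h_1(h_1^3+h_2^3)\not\equiv0$. If $\bm x\in\ker\phi_2$ and $\varpi\mid x_2$, then $\varpi\mid x_1$. Since $\phi_2(\varpi\bm y)=\varpi^2\phi_1(\bm y)$, there are at most two such $\bm x$. Hence $\#\ker\phi_2\le2|\varpi|$.
\end{proof}

For $d\ge1$, let $M_d=\max_{0\le e<d}\int_\TT\rho_e^2$. Note that $M_d\ge1$.

\begin{lemma}\label{lem:descent}
Let $L\ge32$ and $\lambda\ge L|\varpi|$. Let $E\subset\TT$ be a measurable set that contains $\varpi^3\alpha$ whenever $\#U_1(\alpha)\ge L$. Then
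\[
\lambda\meas\{\rho_d\ge\lambda\}\ll\frac1{L|\varpi|^2}\int_E\rho_{d-m}^2+\frac{M_d}{|\varpi|^3}.
\]
\end{lemma}

\begin{proof}
If $\rho_d(\alpha)\ge\lambda$ then $\#U_1(\alpha)\ge L$. By Lemma \ref{lem:shift}, it follows that
\[
\lambda\meas\{\rho_d\ge\lambda\}\le\int_{\#U_1\ge L}\rho_d\le3\int_{\#U_1\ge L}\#U_1.
\]
If $U_i$ has at least $8$ residues modulo $\varpi$, then $n_i\ge\frac78\cdot\frac12(\#U_i)^2\ge\frac13(\#U_i)^2$. Otherwise $\#U_i\le4\,\#U_{i+1}$. We use this for $i=1$ and then for $i=2$. When $\#U_1\ge L$, we obtain
\[
\#U_1\le3n_1/L+12n_2+32(\#U_3-1),
\]
since $\#U_3\ge2$ if the second alternative occurs both times. Lemma \ref{lem:pairs} deals with the first two terms, and \eqref{eq:first} gives $\int_\TT(\#U_3-1)\le2|\varpi|^{-3}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:weak}]
We may assume that $32q\le\lambda\le q^{d+1}$. Let $m$ be maximal with $32q^m\le\lambda$, so that $1\le m\le d$. Lemma \ref{lem:descent}, with $L=32$ and $E=\TT$, gives $\meas\{\rho_d\ge\lambda\}\ll M_d\lambda^{-3}$. It remains to bound $M_d$. For $\lambda_0\ge32q$, integration gives
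\[
\int_\TT\rho_d^2\le\lambda_0^2+O(M_d/\lambda_0).
\]
Fix $\lambda_0$ so that the last term is at most $M_d/2$. Since $\rho_0\le q$, induction on $d$ shows that $M_d\le2\lambda_0^2$.
\end{proof}

We record two consequences of Proposition \ref{prop:weak}. For measurable $E\subset\TT$,
\begin{equation}\label{eq:conseq}
\int_\TT\rho_d^3\ll d+1,\qquad\int_E\rho_d^2\ll(\meas E)^{1/3}.
\end{equation}

\section{Contribution from large radicals}

We next improve Proposition \ref{prop:weak} in all but $O(\log d)$ dyadic ranges.

\begin{proposition}\label{prop:large}
There is a constant $C$ such that, if $d\ge2$ and $d^C\le\lambda\le q^dd^{-C}$, then
\[
\meas\{\alpha\in\TT:\rho_d(\alpha)\ge\lambda\}\ll d^{-1}\lambda^{-3}.
\]
\end{proposition}

This implies the case $p=2$ of Theorem \ref{thm:count}. Indeed, let $d=\deg P$. By \eqref{eq:weyl},
\[
N(P)\le\int_\TT|f_d|^6\ll q^{3d}\sum_{0\le j\ll d}8^j\meas\{\rho_d\ge2^j\}.
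\]
Every term of the sum is $O(1)$ by Proposition \ref{prop:weak}, and all but $O(\log d)$ of them are $O(1/d)$ by Proposition \ref{prop:large}.

\subsection{An invariant}
A dash denotes differentiation in $t$. For $z\in K_\infty$ the derivative $z'$ is a square, and we put $\mathcal Cz=\sqrt{z'}$. This is the Cartier operator. It is additive and preserves $\OK$. From Laurent expansions one sees that $\mathcal C(x^2z)=x\,\mathcal Cz$ and $\psi(\mathcal Cz)=\psi(z)$. Hence
\begin{equation}\label{eq:T}
\psi(\beta\pair hx)=\psi(x\,T_\beta h),\qquad\text{where }T_\beta h=\beta h^2+\mathcal C(\beta h).
\end{equation}
So for $\beta\in\TT$ and $h\in\BB_d$, we have $h\in\Rad_d(\beta)$ if and only if there is a $y=y_\beta(h)\in\OK$ with $|T_\beta h-y|<q^{-d-1}$. In that case $\deg y\le2d$.

Given $\hh\in\Rad_d(\beta)^3$, let $\hh^4$, $\hh'$ and $\bm y^2$ be the column vectors with entries $h_j^4$, $h_j'$ and $y_\beta(h_j)^2$. Put
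\[
\Delta=\det(\hh^4,\hh',\hh),\qquad\Delta_1=\det(\bm y^2,\hh',\hh),\qquad\Delta_2=\det(\hh^4,\bm y^2,\hh),
\]
and define $\Phi_\beta(\hh)=\Delta\Delta_1+\Delta_2^2$. This is a polynomial of degree at most $18d$.

\begin{lemma}\label{lem:divides}
In the notation of \S~\ref{sec:rad}, write $\varpi^3\alpha=\beta+a$ with $\beta\in\TT$ and $a\in\OK$, so that $U_1(\alpha)\subset\Rad_{d-m}(\beta)$. Then $\varpi\mid\Phi_\beta(\hh)$ for all $\hh\in U_1(\alpha)^3$.
\end{lemma}

\begin{proof}
Let $h\in U_1(\alpha)$. We have $T_\beta h+T_ah=\varpi T_\alpha(\varpi h)$, and the right side is within $q^{m-d-1}<1$ of $\varpi\OK$. Thus $y_\beta(h)\equiv T_ah\bmod\varpi$. Squaring gives
\[
y_\beta(h)^2\equiv a^2h^4+ah'+a'h\pmod\varpi.
\]
Hence $\Delta_1\equiv a^2\Delta$ and $\Delta_2\equiv a\Delta$, and the lemma follows.
\end{proof}

\subsection{Vanishing of the invariant}
Let $\mathcal E(d,L)$ be the set of $\beta\in\TT$ for which $\Rad_d(\beta)$ has a subgroup $U$, of order at least $L$, such that $\Phi_\beta$ vanishes on $U^3$.

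\begin{lemma}\label{lem:exceptional}
For $d\ge1$ and $L\ge32$ we have $\meas\mathcal E(d,L)\ll q^{-d/12}+d^{255}L^{-4}$.
\end{lemma}

The proof needs two estimates for a fixed pair $h_1,h_2\in\BB_d$ with $D(h_1,h_2)\ne0$.

\begin{lemma}\label{lem:conic}
The set of $\beta\in\TT$ with $h_1,h_2\in\Rad_d(\beta)$ has measure $O(q^{-4d/3})$.
\end{lemma}

\begin{proof}
Let $G=\{\bm x\in\BB_d^2:\pair{h_1}{x_1}=\pair{h_2}{x_2}\}$. By \eqref{eq:orth}, the measure is $q^{-2d-2}\#G$. We may assume that $d$ is large, and choose a prime $\pi\nmid h_1$ of degree $n=\lfloor2d/3\rfloor+1$. The group $G$ has at most $2q^n$ residues modulo $\pi$.

If $\pi\bm u\in G$, then $\pi\mid h_1^2u_1+h_2^2u_2$. The determinant of two such vectors $\bm u$ is divisible by $\pi$ and has degree at most $2(d-n)<n$, so it vanishes. The multiples of $\pi$ in $G$ thus lie on one line $K\bm u$. The quantities $h_1u_1^2+h_2u_2^2$ and $h_1^2u_1+h_2^2u_2$ are not both zero, since $D(h_1,h_2)\ne0$. Hence this line contains at most two points of $G$, and $\#G\le4q^n$.
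\end{proof}

Put $k(h_1,h_2)=\deg\gcd(h_1,h_2)+d-\max(\deg h_1,\deg h_2)$.

\begin{lemma}\label{lem:rational}
Consider the $\beta\in\TT$ of the form $\gamma+\theta$, where $\gamma\in K$, $\theta\in K_\infty$, and
\[
T_\gamma h_j\in\OK,\qquad|T_\theta h_j|<q^{-d-1}\qquad(j=1,2).
\]
They form a set of measure $O(q^{2k(h_1,h_2)-3d+\ve d})$.
\end{lemma}

\begin{proof}
Let $v$ be a place of $K$, with completed local ring $\OK_v$ and residue field of order $q_v$. Let $0\ne h\in\OK_v$. By Hensel's lemma,
\[
\pair h{h\OK_v}=h^3\{u^2+u:u\in\OK_v\}=h^3\{z\in\OK_v:\Tr\bar z=0\},
\]
where $\Tr$ is the trace from the residue field to $\FF_2$. This group has index $2q_v^{3v(h)}$ in $\OK_v$. It has index $q_v^{v(h)}$ in $\pair h{\OK_v}$, since $\{0,h\}\subset h\OK_v$. Therefore
\begin{equation}\label{eq:index}
[\OK_v:\pair h{\OK_v}]=2q_v^{2v(h)}.
\end{equation}
If $v$ is a prime not dividing $D(h_1,h_2)$, then $\pair{h_1}{\OK_v}$ and $\pair{h_2}{\OK_v}$ are distinct subgroups of index $2$, and their sum is $\OK_v$.

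By \eqref{eq:T}, the character $z\mapsto\psi(\gamma z)$ is trivial on $\pair{h_1}\OK+\pair{h_2}\OK$. By the Chinese remainder theorem, the image of this group in any $\OK/r$ has index at most $2^{\omega(D(h_1,h_2))}|\gcd(h_1,h_2)|^2$. Hence there are $O(q^{\ve d}|\gcd(h_1,h_2)|^2)$ possibilities for $\gamma$ modulo $\OK$.

Now let $h$ be whichever of $h_1,h_2$ has the larger degree. By \eqref{eq:T}, the element $\theta$ annihilates $\pair h{t^d\OK_\infty}$. By \eqref{eq:index}, this group has index $2q^{2(d-\deg h)}$ in $t^{3d}\OK_\infty$. So $\theta$ lies in a group of measure $2q^{2(d-\deg h)-3d-1}$. Multiplying the two bounds proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:exceptional}]
Let $\beta\in\mathcal E(d,L)$, with associated subgroup $U$. There are three cases.

\emph{Case 1: $h_1'h_2=h_1h_2'$ for all $h_1,h_2\in U$.}
Since $\#U>4$, there is a pair in $U$ with $D(h_1,h_2)\ne0$. Its ratio is a square, so $h_j=h_0u_j^2$ for some $h_0,u_1,u_2\in\OK$. There are $O(dq^d)$ such pairs in $\BB_d^2$. By Lemma \ref{lem:conic}, this case has measure $O(dq^{-d/3})$.

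\emph{Case 2: we are not in Case 1, and $\Delta$ vanishes on $U^3$.}
Then the vectors $(h',h)$, for $h\in U$, span $K^2$, and there are $\gamma,\gamma_1\in K$ with $h^4=\gamma h'+\gamma_1h$ on $U$. Differentiating gives $(\gamma'+\gamma_1)h'+\gamma_1'h=0$, whence $\gamma_1=\gamma'$. Thus $\gamma\ne0$ and
\[
h^4\,\mathrm dt=\mathrm d(\gamma h)\qquad(h\in U).
\]
At each place $v$ it follows that $3v(h)\ge v(\gamma)-v(\mathrm dt)-1$. Let $\Sigma$ be the finite set of places at which equality holds for some non-zero $h\in U$.

For $v\in\Sigma$, let $\mu_v$ be the least valuation of an element of $U$, and let $h_v$ be the coefficient of order $\mu_v$ in the local expansion of $h$. The map $h\mapsto h_v$ is additive. Comparing lowest terms in the last display gives $h_v^4=c_vh_v$, for a constant $c_v$. So $h_v$ takes at most four values. Suppose that $h\ne0$ and that $h_v=0$ for all $v\in\Sigma$. Then $3v(h)\ge v(\gamma)-v(\mathrm dt)$ at every place, and taking degrees of divisors gives $0\ge2$. This contradiction shows that $4^{\#\Sigma}\ge L$.

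Let $n$ be the largest integer with $4^n<L$. Some non-zero $h\in U$ has $h_v=0$ at $n$ places of $\Sigma$. At least $n-1$ of these places are finite, and at those $v(h)>\mu_v\ge0$. Hence $256^{\omega(h)}\gg L^4$. By \eqref{eq:first} and the mean value of the $256$-fold divisor function, this case has measure
\[
\ll L^{-4}q^{-d}\sum_{0\ne h\in\BB_d}256^{\omega(h)}\ll d^{255}L^{-4}.
\]

\emph{Case 3: $\Delta\ne0$ for some $\hh\in U^3$.}
Then $D(h_1,h_2)\ne0$, since otherwise the first two rows of the determinant would be dependent. Put $\gamma=\Delta_2/\Delta$. As $\Phi_\beta(\hh)=0$, Cramer's rule gives
\[
\bm y^2=\gamma^2\hh^4+\gamma\hh'+\gamma_1\hh
\]
for some $\gamma_1\in K$. Differentiating shows again that $\gamma_1=\gamma'$. Thus $y_\beta(h_j)=T_\gamma h_j$, and $\beta$ has the form described in Lemma \ref{lem:rational}.

There are $O(q^{2d-k})$ pairs with $k(h_1,h_2)=k$. We use Lemma \ref{lem:rational} for $k\le3d/4$, and Lemma \ref{lem:conic} for $k>3d/4$. This case therefore has measure
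\[
\ll q^{-d/4+\ve d}+q^{5d/4-4d/3}\ll q^{-d/12},
\]
on taking $\ve$ small.
\end{proof}

\subsection{Proof of Proposition \ref{prop:large}}
Take $C=11000$ and $L=d^{300}$. Let $m$ be maximal with $Lq^m\le\lambda$. Then $q^m\asymp\lambda/L\ge d^{C-300}$ and $q^{d-m}\ge d^C$. We may assume that $d$ is large, so that $1\le m<d$.

For a prime $\varpi$ of degree $m$, let $E_\varpi$ be the set of $\beta\in\TT$ for which $\Rad_{d-m}(\beta)$ has a subgroup $U$, of order at least $L$, such that $\varpi\mid\Phi_\beta(\hh)$ for all $\hh\in U^3$. By Lemma \ref{lem:divides}, we may take $E=E_\varpi$ in Lemma \ref{lem:descent}.

If $\beta\in E_\varpi\setminus\mathcal E(d-m,L)$, then $\varpi$ divides a non-zero value of $\Phi_\beta$. For a given $\beta$, this happens for at most $18d\rho_{d-m}(\beta)^3/m$ primes of degree $m$. There are $\gg q^m/m$ such primes in total. By \eqref{eq:conseq} and Lemma \ref{lem:exceptional}, one of them satisfies
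\[
\meas E_\varpi\ll q^{-(d-m)/12}+d^{255}L^{-4}+d^2q^{-m}\ll(dL)^{-3}.
\]
For this prime, \eqref{eq:conseq} gives $\int_{E_\varpi}\rho_{d-m}^2\ll(dL)^{-1}$. Since $M_d\ll1$, Lemma \ref{lem:descent} yields
\[
\lambda\meas\{\rho_d\ge\lambda\}\ll\frac1{dL^2q^{2m}}+\frac1{q^{3m}}\ll\frac1{\lambda^2}\Big(\frac1d+\frac{L^3}\lambda\Big)\ll\frac1{d\lambda^2}.
\]
This proves the proposition, and completes the proof of Theorem \ref{thm:count}. \qed

\section{Final remarks}\label{sec:final}

\subsection{Proof of Theorem \ref{thm:main}}
Let $d=\lfloor n/3\rfloor$, and let $r(k)$ be the number of representations $k=x^3+y^3+z^3$ with $x,y,z$ monic of degree $d$. Since $p\ne3$, any $k$ with $r(k)>0$ has degree exactly $3d\le n$, and so it lies in both sets. We have $\sum_kr(k)=q^{3d}$ and $\sum_kr(k)^2\le N(t^d)$. By Cauchy--Schwarz and Theorem \ref{thm:count},
\[
\#\{k:r(k)>0\}\ge\frac{q^{6d}}{N(t^d)}\gg\frac{q^n}{\LL(n)},
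\]
as claimed. \qed

\subsection{What remains open}
Positive density would follow from $N(P)\ll|P|^3$, and neither of our arguments reaches this.

For $p>3$, the loss occurs in Lemma \ref{lem:pointwise}, where we discard the oscillation of $u^{-R}$ in Cauchy's formula. In the independent model the remaining integral has mean of order $X^{1/4}$. We therefore expect that any smaller exponent requires the use of this oscillation, or of cancellation in the sum over $\cc$.

For $p=2$, the main difficulty lies with radicals of order at most $d^C$. Lemma \ref{lem:descent} can only use primes whose norm is smaller than the radical. A non-zero polynomial of degree $O(d)$ may be divisible by every prime of norm up to about $d$, so at such primes Lemma \ref{lem:divides} gives no saving by itself. To go further along these lines, one would need to show that the values of $\Phi_\beta$ are seldom divisible by many small primes.

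\end{document}
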